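\documentclass[12pt,fleqn]{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{observation}[definition]{Observation}
\newenvironment{proof}{\trivlist\item[\hskip\labelsep{\it Proof.}]}{~\hspace{\fill}~$\Box$\endtrivlist}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\id}{{\rm id}}
\newcommand{\re}{{\rm Re}\,}

\begin{document}
\title{Fatou--Bieberbach domains omitting a divisor of low degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The complement of any simple normal crossings divisor of degree at most $n$ in $\PP^n$, $n\geq 2$, contains an open set biholomorphic to $\C^n$. This follows from a criterion in terms of $n$ transversal families of entire curves, which requires no automorphisms of the ambient manifold. The same construction produces an open copy of $\C^3$ in $Y\times\C$ for every K3 surface $Y$ with two elliptic fibrations.
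\end{abstract}

\section*{Introduction}
In this paper we study which algebraic hypersurfaces $D$ can be omitted by an injective holomorphic map $\C^n\rightarrow\PP^n$. An open subset of a complex manifold that is biholomorphic to $\C^n$ is called a {\it Fatou--Bieberbach domain}. Let $D$ have simple normal crossings. If $\deg D\geq n+2$, then every holomorphic map $\C^n\rightarrow\PP^n\setminus D$ is degenerate \cite{CG}. Our main result, Theorem \ref{main}, is that {\it for $n\geq2$ and $\deg D\leq n$ the manifold $\PP^n\setminus D$ always contains a Fatou--Bieberbach domain}. The one remaining degree, $n+1$, is not treated here. It includes the question for $\C^*\times\C^*$, see \cite[Problem 4.3]{FK}.

We recall the closest earlier work. A Fatou--Bieberbach domain in $\C^2$ can omit a line \cite{Ni,RR1}, and this settles the cases of $n$ hyperplanes and of a quadric. Algebraic sets of codimension two can be omitted \cite{BH}. Stein manifolds with the density property contain Fatou--Bieberbach domains \cite{V}. These constructions rest on large groups of automorphisms. Recently, complements of smooth cubics \cite{X} and varieties with a very free $\mathbb{A}^1$-curve \cite[Theorem 5.3]{ADGWX} were shown to be Oka manifolds. With \cite{CZ}, this gives nondegenerate maps $\C^n\rightarrow\PP^n\setminus D$ for smooth $D$ of degree at most $n$. The Oka property does not give injective maps, as compact tori show. As far as we know, no Fatou--Bieberbach domain in $\PP^n$ was known to omit a smooth hypersurface of degree at least three.

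Our approach replaces automorphisms by {\it tubes}, that is, local families of disjoint entire curves. A {\it star} consists of a coordinate polydisc and $n$ tubes leaving it in the coordinate directions (Section 1). For $n\geq3$, a star with one injective tube can be enlarged to a star with $n$ injective tubes. Iteration yields a Fatou--Bieberbach domain (Section 2). In Section 3 the tubes in $\PP^n\setminus D$ are obtained from rational curves that meet $D$ in one or two points. Section 4 treats products $Y\times\C$, where $Y$ has enough genus one fibrations.

\section{Tubes and stars}
We use the maximum norm on $\C^n$, with standard basis $e_1,\dots,e_n$, and write $\Delta_r=\{|z|<r\}$. Unless stated otherwise, the constants in $O(\cdot)$ and $\asymp$, and the meaning of `small', depend only on $n$. The following consequence of the Cauchy estimates is used throughout. If a holomorphic map $g$ satisfies $|g-\id|\leq\eta$ with $\eta$ small, then at a fixed distance from the boundary of its domain the derivatives of $g-\id$ are $O(\eta)$, the map $g$ is injective, and $g^{-1}$ is defined and equals $\id+O(\eta)$.

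Let $X$ be a complex manifold of dimension $n$. A {\it tube} at $x_0\in X$ is a locally biholomorphic map $T:B\times\C\rightarrow X$, where $B\subset\C^{n-1}$ is a polydisc centred at $0$ and $T(0,0)=x_0$, with the following property for some $\ell>0$:
\[T(b,z)=T(b',z')\ \mbox{ implies }\ b=b',\ \mbox{ and either } z=z' \mbox{ or } |z-z'|\geq\ell .\]
The leaves $T(\{b\}\times\C)$ may be copies of $\C$, of $\C^*$, or elliptic curves. The {\it direction} of $T$ is $\partial_zT(0,0)$. Two tubes $T,T'$ at $x_0$ are {\it separated} if every neighbourhood of $x_0$ contains $T(\delta B\times\C)\cap T'(\delta B'\times\C)$ for some $\delta>0$.

Put $P_j=\{z\in\C^n:|z_l|<1\mbox{ for all }l\neq j\}$ and $P_j(s)=\{z\in P_j:|z_j|<s\}$. The $z_l$ with $l\neq j$ are the {\it base coordinates} of $P_j$.

\begin{definition}{\rm
Let $\eta>0$. An {\it $\eta$-star} in $X$ consists of an injective holomorphic map $\Phi:\Delta_4\rightarrow X$ and holomorphic maps $T_j:P_j\rightarrow X$, $1\leq j\leq n$, with images $U_j$, such that:\\
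(S1) On $P_j(3)$ one has $T_j=\Phi\circ g_j$ with $|g_j-\id|\leq\eta$.\\
(S2) If $T_j(z)=T_j(z')$, then $z,z'$ have the same base coordinates, and either $z_j=z'_j$ or $|z_j-z_j'|\geq1$.\\
(S3) $U_i\cap U_j\subset T_j(P_j(2))$ for all $i\neq j$.\\
The star is {\it centred} if $g_j(0)=0$ for all $j$.}
\end{definition}
By (S2), each base coordinate $z_l$ of $P_a$ defines a function $z^{(a)}_l$ on $U_a$. By (S1) and (S3), a point of $U_a\cap U_b$, $a\neq b$, can be written as $T_a(\xi)=T_b(\xi')$ with $\xi\in P_a(2)$, $\xi'\in P_b(2)$ and $|\xi-\xi'|\leq2\eta$. In particular
\begin{equation}\label{compare}
|z_l^{(a)}-z_l^{(b)}|\leq2\eta\quad\mbox{on }U_a\cap U_b,\ \mbox{ for } l\notin\{a,b\}.
\end{equation}

\begin{lemma}\label{start}
Let $n$ pairwise separated tubes at $x_0$ with independent directions be given, and let the first be injective. For every $\eta>0$ there is a centred $\eta$-star with $\Phi(0)=x_0$ and $T_1$ injective.
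\end{lemma}
\begin{proof}
Choose a local parametrization $\varphi$ of $X$ with $\varphi(0)=x_0$ such that $\partial_j\varphi(0)$ is the direction of the $j$th tube $S_j$. Let $z_j$ be the leaf variable of $S_j$. After composing $S_j$ with a linear map fixing $e_j$, and shrinking its base, $\varphi^{-1}\circ S_j$ is tangent to the identity at $0$. Put $\Phi(z)=\varphi(\epsilon z)$ and $T_j(z)=S_j(\epsilon z)$. For sufficiently small $\epsilon$, (S1) and (S2) hold and $g_j(0)=0$.

Choose $r$ with $|\varphi^{-1}S_j(z)-z|\leq|z|/10$ on $\Delta_r$ for all $j$. By separation, $U_i\cap U_j\subset S_i(\Delta_r)\cap S_j(\Delta_r)$ for sufficiently small $\epsilon$. So a point of $U_i\cap U_j$ equals $S_j(\epsilon z)=S_i(\epsilon z')$ with $\epsilon z,\epsilon z'\in\Delta_r$. Since it determines its base coordinates, $z\in P_j$ and $z'\in P_i$. With $s=\max(|z|,|z'|)$ one has $|z-z'|\leq s/5$. Hence $s\leq1+s/5$, so $s<2$. This is (S3).
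\end{proof}

Zooming in improves a star.

\begin{lemma}\label{zoom}
There is a constant $C_1$ with the following property. Let $0<\tau\leq1/10$ and $\eta\leq\tau/C_1$. Every $\eta$-star $(\Phi,T_j)$ gives a centred $C_1\tau\eta$-star $(\Phi',T_j')$ with $\Phi'(z)=\Phi(\tau Lz)$, where $L=I+O(\eta)$ is linear. If $T_j$ is injective, then so is $T'_j$.
\end{lemma}
\begin{proof}
Put $a_j=g_j^{-1}(0)=O(\eta)$ and $A_j=dg_j(a_j)=I+O(\eta)$. Define $L$ by $Le_j=A_je_j$ for all $j$. Then $L_j=A_j^{-1}L$ fixes $e_j$. Therefore $T_j'(z)=T_j(a_j+\tau L_jz)$ is defined on $P_j$ and satisfies (S2). Taylor's formula gives $(\tau L)^{-1}g_j(a_j+\tau L_jz)=z+O(\tau\eta)$ on $P_j(3)$, with value $0$ at $0$. This is (S1).

Write a point of $U'_i\cap U'_j$ as $T_j(\xi)=T_i(\xi')$ with $|\xi-\xi'|\leq2\eta$. By (S2), $\xi=a_j+\tau L_jz$ for some $z\in P_j$, and $|\xi'_j|\leq\tau+O(\eta)$. Thus $|z_j|\leq1+O(\eta/\tau)<2$, which is (S3).
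\end{proof}

\section{The enlargement of a star}
\subsection{Approximation and gluing on strips}
Let $E\subset\C$ be a finite union of disjoint closed discs and closed vertical strips. Then $\PP^1\setminus E$ is connected and locally connected. Arakelian's theorem (see \cite{RR2}) says that every function holomorphic near such a set $E$ is a uniform limit on $E$ of entire functions.

\begin{lemma}\label{approx}
{\rm (1)} Let $f$ be holomorphic near $E$, let $a\notin E$ and $\epsilon>0$. There is a holomorphic $g$ on $\C\setminus\{a\}$ with $|g(p)-f(p)|\leq\epsilon/|p-a|$ on $E$.\\
{\rm (2)} Let $f(p,y)$ be bounded and holomorphic for $p$ near $E$ and $|y|<r$, and let $r'<r$. Then $f$ is a uniform limit on $E\times\{|y|\leq r'\}$ of entire functions.
\end{lemma}
\begin{proof}
For (1), approximate $(p-a)f$. For (2), truncate the Taylor series in $y$ and approximate its finitely many remaining coefficients.
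\end{proof}

Write $\Sigma(a,b)=\{p\in\C:a<\re p<b\}$ and let $Q_r\subset\C^{n-1}$ be the polydisc of radius $r$. The first coordinate of a point $x\in\C\times Q_r$ is denoted by $p$. Put $S_+=\Sigma(1,9)$ and $S_-=\Sigma(-9,-1)$. The next lemma is a variant, for unbounded strips, of Forstneri\v{c}'s method of gluing by splitting a map close to the identity \cite[\S 4]{F}.

\begin{lemma}\label{glue}
Let $F_-,F_0,F_+$ be injective holomorphic maps to $X$, defined on the products of $Q_4$ with $\Sigma(-\infty,0)$, $\Sigma(-10,10)$, $\Sigma(0,\infty)$ respectively. Suppose that $\epsilon$ is small and that:\\
{\rm (a)} $F_0=F_\pm\circ(\id+\gamma_\pm)$ on $S_\pm\times Q_3$, with $\gamma_\pm$ holomorphic and $|\gamma_\pm|\leq\epsilon/|p|$;\\
{\rm (b)} $F_\iota(x)=F_{\iota'}(x')$ implies $|p-p'|\leq1/2$, for all $\iota,\iota'\in\{-,0,+\}$.\\
Then there is an injective holomorphic $F:\C\times Q_1\rightarrow X$ which equals $F_\iota\circ(\id+O(\epsilon))$, for $\iota=-,0,+$, over $\Sigma(-\infty,-2)$, $\Sigma(-8,8)$, $\Sigma(2,\infty)$ respectively.
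\end{lemma}
\begin{proof}
Let $d$ be holomorphic on $\Sigma(2,8)\times Q_2$ with $|d|\leq1/|p|$. Cauchy's formula in $p$, along two vertical lines, gives a decomposition $d=d^l+d^r$, linear in $d$, with $d^l$ holomorphic for $\re p<8$ and $d^r$ holomorphic for $\re p>2$. By the Cauchy--Schwarz inequality the integral along a line at distance at least $1$ from $p$ is $O(1)$. So $d^l=O(1)$ for $\re p\leq6$ and $d^r=O(1)$ for $\re p\geq4$. Since their sum is $d$, both are $O(1)$ on their whole domains. There is a similar decomposition over $\Sigma(-8,-2)$.

For a holomorphic map $a_0:\Sigma(-8,8)\times Q_2\rightarrow\C^n$ with $|a_0|\leq1/2$, put $d_\pm=\gamma_\pm\circ(\id+a_0)$ over $\pm\Sigma(2,8)$. At distance at least $1/2$ from the boundary of $S_\pm\times Q_3$, the map $\gamma_\pm$ and its derivative are $O(\epsilon/|p|)$. Hence $a_0\mapsto-d_-^r-d_+^l$ is a contraction for the supremum norm. Let $a_0=O(\epsilon)$ be its fixed point. Put $a_-=d_-^l-d_+^l$ for $\re p<-2$ and $a_+=d_+^r-d_-^r$ for $\re p>2$. On the overlaps $a_\pm=a_0+d_\pm$. By (a), the maps $F_\iota\circ(\id+a_\iota)$ glue to a map $F$.

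If $F(x)=F(x')$ with $x,x'\in\C\times Q_1$, then $|p-p'|<1$ by (b). So $p,p'$ lie together in one of $\Sigma(-\infty,-3)$, $\Sigma(-7,7)$, $\Sigma(3,\infty)$. On the product of this set with $Q_1$ the corresponding map $\id+a_\iota$ is injective. Thus $x=x'$.
\end{proof}

\subsection{The new tubes}
Put $\rho=1/(100n)$ and $m(w)=\rho w/(w-200)$. For $R\geq1$, let $\Lambda_j$ be the map that multiplies the $j$th coordinate by $R$ and applies $m$ to each of the others.

\begin{proposition}\label{step}
Let $n\geq3$. There are constants $\eta_0,C_2>0$, depending only on $n$, with the following property. Let an $\eta$-star with $\eta\leq\eta_0$ be given and suppose that $T_j$ is injective. Then for every $R\geq1$ there is a $C_2\eta$-star $(\Phi',T'_1,\dots,T'_n)$ such that $\Phi'=T_j\circ\Lambda_j$ and all $T_i'$ are injective.
\end{proposition}

The tube $T_i'$ is modelled on a hyperbola in the $(z_i,z_j)$-plane. Its two ends run out along $T_j$ and $T_i$, and its two poles are replaced by a single essential singularity on the neck. The neck slides along a third tube $T_k$, and this keeps the two ends apart.

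\begin{proof}
Take $T_j'=T_j\circ\Lambda_j$. Fix $i\neq j$ and choose $k\notin\{i,j\}$. Points of $\C^n$ are written $(z_i,z_j,y)$ with $y\in\C^{n-2}$, and $e_k$ is regarded as a vector in $y$-space. Points of $\C\times Q_r$ are written $x=(p,u,v)$ with $u\in\C$, $v\in\C^{n-2}$. Let $c=c_i$ be $10\rho$ times the index $i$, so that $c\leq1/10$. Put
\[\zeta_-(p)=\rho\,\frac{p+100}{p-100}=m(p+100),\qquad \zeta_+(p)=\frac{\rho^2}{\zeta_-(p)},\qquad\theta(p)=\frac{\eta}{(p+100)^3}.\]
The M\"obius map $\zeta_\pm$ sends the half plane $\pm\re p>0$ onto the disc $|\zeta|<\rho$. On $\Sigma(-10,10)$ one has $0.8\rho<|\zeta_\pm|<1.25\rho$ and $|\zeta_\pm-\rho|\asymp(1+|p|)^{-1}$. For $p$ in this strip,
\begin{equation}\label{moeb}
\zeta'=\zeta_\pm(p)+O\Big(\frac{\eta}{(1+|p|)^3}\Big)\ \Longrightarrow\ \zeta'=\zeta_\pm(p')\mbox{ with }p'=p+O\Big(\frac{\eta}{1+|p|}\Big).
\end{equation}

\noindent{\it Coordinates near the neck}. Put
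\[\begin{array}{ll}
N_-(\zeta,s,y)=(\zeta+s,\ c+\rho^2/\zeta,\ y),& W_-(\zeta,y;z)=T_j(\zeta,z,y),\\[1mm]
N_+(\zeta,s,y)=(\rho^2/\zeta+s,\ c+\zeta,\ y+\frac12e_k),& W_+(\zeta,y;z)=T_i(z,c+\zeta,y+\frac12e_k).
\end{array}\]
For $\rho/4<|\zeta|<4\rho$, $|s|<\rho$, $|y|<10\rho$, the maps $N_\pm$ have values in $\Delta_{0.6}$. By (S1) one has there $T_k\circ N_\pm=W_\pm(\lambda_\pm;h_\pm)$, with holomorphic maps
\[\begin{array}{ll}
\lambda_-=(\zeta+s,y)+O(\eta),& h_-=c+\rho^2/\zeta+O(\eta),\\[1mm]
\lambda_+=(\zeta,y)+O(\eta),& h_+=\rho^2/\zeta+s+O(\eta).
\end{array}\]
Let $\alpha_\pm(\zeta,y)$ be the Taylor polynomial of degree two in $\zeta-\rho$ of $\lambda_\pm(\zeta,0,y)$. Then $\alpha_\pm=\id+O(\eta)$ on the {\it whole} polydisc $|\zeta|<4\rho$, $|y|<10\rho$. Define $(\zeta',y')=\alpha_\pm^{-1}\lambda_\pm(\zeta,s,y)$. For $\rho/3<|\zeta|<3\rho$, $|s|<\rho/10$, $|y|<9\rho$ one has
\begin{equation}\label{neck}
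\begin{array}{l}
T_k\circ N_\pm(\zeta,s,y)=W_\pm(\alpha_\pm(\zeta',y');h_\pm),\\[1mm]
(\zeta',y')=(\zeta,y)+O(\eta|\zeta-\rho|^3+|s|).
\end{array}
\end{equation}
For $s=0$ we can solve for $(\zeta,y)$ and write $h_\pm=f_\pm(\zeta',y')$. Here $f_\pm$ is holomorphic for $\rho/2<|\zeta|<2\rho$, $|y|<8\rho$, with $f_-=c+\rho^2/\zeta+O(\eta)$ and $f_+=\rho^2/\zeta+O(\eta)$.

For $0.7\rho<|\zeta|<1.5\rho$, $|s|<\rho/10$, $|y|<7\rho$, the function $h_\pm-f_\pm(\zeta',y')$ is divisible by $s$. It equals $\rho^2s/(\zeta(\zeta+s))+O(\eta)$ for the sign $-$ and $s+O(\eta)$ for the sign $+$. Put $\kappa_-(\zeta)=\rho^2/\zeta^2$ and $\kappa_+=1$. The quotient by $s\kappa_\pm$ is $O(1)$, and it is $1+O(\eta)$ for $s=0$. Let $b_\pm(y)=1+O(\eta)$ be its value at $\zeta=\rho$, $s=0$. On a slightly smaller domain,
\begin{equation}\label{height}
h_\pm-f_\pm(\zeta',y')=s\,\kappa_\pm(\zeta)\,b_\pm(y)\,\big(1+O(\eta|\zeta-\rho|+|s|)\big).
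\end{equation}

\noindent{\it Auxiliary functions}. Let $E_\pm=\{\frac12\leq\pm\re p\leq\frac{19}{2}\}$ and $K=\{|p+100|\leq5\}$. Lemma \ref{approx}(1), with $a=100$, gives a holomorphic $\sigma$ on $\Sigma(-10,10)$ with
\[\sigma=O(\eta/|p|)\mbox{ on }E_-,\qquad\sigma=\textstyle\frac12+O(\eta/|p|)\mbox{ on }E_+.\]
Applied to logarithms, it gives a holomorphic $\theta_-$ without zeros on $\Sigma(-\infty,0)$ with
\[\theta_-=\theta\,\kappa_-(\zeta_-)\,(1+O(\eta/|p|))\mbox{ on }E_-,\qquad\theta_-=R(1+O(\eta))\mbox{ on }K.\]
Put $\theta_+=\theta$. Finally, there are holomorphic functions $q_\pm(p,y)$, for $\pm\re p>0$ and $|y|<5\rho$, with
\[q_\pm=f_\pm(\zeta_\pm(p),y)+O(\eta^2|p|^{-4})\mbox{ over }E_\pm,\qquad q_-=O(\eta)\mbox{ over }K.\]
Indeed, write $f_\pm=f^0+(\zeta-\rho)^4f^1$ with $f^0$ a polynomial of degree at most three in $\zeta$, and substitute $\zeta=\zeta_\pm(p)$. Take $q_\pm=f^0+(\zeta_\pm-\rho)^4q^1$, where $q^1$ is within $\eta^2$ of $f^1$ over $E_\pm$ and, for the sign $-$, within $\eta^2$ of $-f^0/(\zeta_--\rho)^4$ over $K$. Lemma \ref{approx}(2) provides $q^1$. No bounds are needed for $\sigma,\theta_-,q_\pm$ elsewhere, so all constants below are independent of $R$.

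\medskip\noindent{\it The three pieces}. On the domains of Lemma \ref{glue} define
\begin{align*}
F_0(x)&=T_k\big(\zeta_-(p)+\theta(p)u,\ c+\zeta_+(p),\ \rho v+\sigma(p)e_k\big),\\
F_\pm(x)&=W_\pm\big(\alpha_\pm(\zeta_\pm(p),\rho v);\ q_\pm(p,\rho v)+b_\pm(\rho v)\theta_\pm(p)u\big).
\end{align*}
These maps are injective. For $F_0$, the base coordinates determine $p$, $u$ and all components of $v$ except $v_k$. Since $8\rho<1$, (S2) determines $v_k$ as well. For $F_\pm$, the base coordinates determine $p$ and $v$. Then $u$ is determined for $F_-$ because $T_j$ is injective, and for $F_+$ by (S2), because $|\theta_+|\leq\eta$.

\medskip\noindent{\it Condition {\rm (a)} of Lemma {\rm\ref{glue}}}. Let $x\in S_\pm\times Q_3$. Then $F_0(x)=T_k\circ N_\pm(\zeta,s,y)$ with
\[\zeta=\zeta_\pm(p),\qquad s=\theta(p)u=O(\eta|p|^{-3}),\qquad y=\rho v+O(\eta/|p|).\]
By (\ref{neck}) and (\ref{moeb}), $(\zeta',y')=(\zeta_\pm(p'),\rho v')$ with $(p',v')=(p,v)+O(\eta/|p|)$. In particular $p'\in E_\pm$. So $F_0(x)=F_\pm(p',u',v')$, where
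\[u'=\frac{h_\pm-q_\pm(p',y')}{b_\pm(y')\theta_\pm(p')}.\]
The denominator equals $\theta(p)\kappa_\pm(\zeta)b_\pm(y)(1+O(\eta/|p|))$ and has modulus $\asymp\eta|p|^{-3}$. By (\ref{height}) and the choice of $q_\pm$ one finds $u'=u+O(\eta/|p|)$. Thus (a) holds with $\epsilon=O(\eta)$.

\medskip\noindent{\it Condition {\rm (b)}}. On the image of $F_-$ one has $|z_k^{(j)}|<5\rho$, and on the image of $F_+$ one has $|z_k^{(i)}-\frac12|<5\rho$. By (\ref{compare}) these images are disjoint.

Suppose that $F_0(x)=F_\pm(x')$. By (S3) and the bounds just given, this point is $T_k(\xi)$, where $\xi_k$ is within $6\rho$ of $0$ (for the sign $-$) or of $\frac12$ (for the sign $+$). By (S2) the base coordinates of $\xi$ are those in the formula for $F_0(x)$. So $\xi=N_\pm(\zeta_\pm(p),\theta(p)u,y)$ for some $|y|<6\rho$. Now (\ref{neck}), (S2) and the injectivity of $\alpha_\pm$ give $\zeta_\pm(p')=\zeta_\pm(p)+O(\eta(1+|p|)^{-3})$. By (\ref{moeb}), $p'=p+O(\eta)$.

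\medskip\noindent{\it The new star}. Let $F$ be given by Lemma \ref{glue}, and define on $P_i$
\[T_i'(w)=F\big(w_i-100,\ w_j,\ (m(w_l)/\rho)_{l\neq i,j}\big).\]
This map is injective, so (S2) holds. Call $T_i'(w)$ an {\it inner} point of $U'_i$ if $\re w_i<98$, and an {\it outer} point otherwise. All points of $U_j'$ count as inner. By the formula for $F_-$, an inner point equals $T_j(z)$ with
\begin{equation}\label{inner}
z_l=m(w_l)+O(\eta)\quad\mbox{for all }l\neq j.
\end{equation}
If $|w_i|<3$, then moreover $z_j=R(w_j+O(\eta))$, by the choice of $q_-$ and $\theta_-$ over $K$. Thus $T_i'=\Phi'\circ(\id+O(\eta))$ on $P_i(3)$, which is (S1).

Carry this out for every $i\neq j$. It remains to verify (S3). An outer point of $U_i'$ lies in the image of $F_0$ or of $F_+$. So it lies in $U_k$ and has $|z_i^{(k)}|>\rho/2$, or it lies in $U_i$ and has $|z_k^{(i)}|>1/4$. In both cases its base coordinate $z_j$ is within $2\rho$ of $c_i$.

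Let $a\neq i$. Such a point is not an outer point of $U'_a$, by (\ref{compare}) with $l=j$, since $|c_i-c_a|\geq10\rho$. Nor is it an inner point of $U'_a$, by (\ref{compare}) with $l=i$ or $l=k$, since those points have $|z_i^{(j)}|<\rho/100$ and $|z_k^{(j)}|<2\rho$. Hence a common point $T'_i(w)=T'_a(w')$ is inner for both tubes. By (\ref{inner}), $m(w_i)=m(w_i')+O(\eta)$ with $|w_i'|<1$, and so $|w_i|<2$. If $a=j$, then (S1) and the injectivity of $T_j$ also give $|w_j'|<2$. This proves (S3) for all ordered pairs.
\end{proof}

\begin{observation}\label{weak}
A star with a global coordinate.\\
{\rm Suppose that there is a function $\omega$ on $X$ with $\omega\circ\Phi=z_j$ and $\omega\circ T_a=z_j$ for all $a$. Then Proposition \ref{step} remains true if (S3) is assumed only for the intersections $U_a\cap U_j$, in both orders.

Indeed, the other intersections were used in two places. The first is (\ref{compare}) with $l=j$, which is now trivial. The second is condition (b) for the pair $F_0,F_+$. Now the first components of $\lambda_+$ and $\alpha_+$ are exactly $\zeta$. So $\omega\circ F_0$ and $\omega\circ F_+$ both equal $c+\zeta_+(p)$, and $F_0(x)=F_+(x')$ implies $p=p'$.}
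\end{observation}

\subsection{The limit domain}
\begin{proposition}\label{limit}
Let $n\geq3$ and let $\eta$ be small. If $X$ has a centred $\eta$-star with $T_1$ injective, then $\Phi(0)$ lies in a Fatou--Bieberbach domain of $X$.
\end{proposition}
\begin{proof}
Put $\tau=\min(\frac1{10},\frac1{C_1C_2})$ and $R=2(200/\rho)^{n-1}\tau^{-n}$. These numbers depend only on $n$. Let a centred $\eta$-star with $T_j$ injective be given. Proposition \ref{step}, followed by Lemma \ref{zoom}, turns it into a centred $\eta$-star with all tubes injective and with chart $\Phi''=T_j\circ\Lambda_j\circ\tau L$. On a fixed neighbourhood of $0$ one has
\[\Phi=\Phi''\circ(\tau L)^{-1}\circ\Lambda_j^{-1}\circ g_j^{-1}.\]
This change of charts fixes $0$ and equals $\tau^{-1}\Lambda_j^{-1}+O(\eta)$.

Do this for $j=1,\dots,n$ in turn. Since $m'(0)=-\rho/200$, the composition of the $n$ maps $\tau^{-1}\Lambda_j^{-1}$ has derivative $\pm\frac12I$ at $0$. Repeat the cycle indefinitely. For suitable $r>0$ and small $\eta$, one obtains injective maps $\Phi_\nu:\Delta_r\rightarrow X$ with $\Phi_0=\Phi$ and
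\[\Phi_\nu=\Phi_{\nu+1}\circ h_\nu,\qquad h_\nu(0)=0,\qquad\|dh_\nu\mp\textstyle\frac12I\|\leq\frac1{20}\ \mbox{ on }\Delta_r.\]

The rest is the usual linearization of an attracting sequence, as in \cite{RR1,W}. Put $A_\nu=dh_\nu(0)$. Then $|h_\nu(z)|\leq0.55|z|$, $\|A_\nu^{-1}\|\leq1/0.45$ and $h_\nu(z)=A_\nu z+O(|z|^2)$. Since $0.55^2<0.45$, the limit
\[\psi_\nu=\lim_{\mu\rightarrow\infty}(A_\mu\cdots A_\nu)^{-1}\,h_\mu\circ\dots\circ h_\nu\]
exists on $\Delta_r$. It satisfies $\psi_\nu=A_\nu^{-1}\psi_{\nu+1}\circ h_\nu$ and $\psi_\nu(z)=z+O(|z|^2)$, uniformly in $\nu$. After shrinking $r$, every $\psi_\nu$ is injective and its image contains $\Delta_{r/2}$.

The sets $\Phi_\nu(\Delta_r)$ increase, and the maps $(A_{\nu-1}\cdots A_0)^{-1}\psi_\nu\circ\Phi_\nu^{-1}$ glue to an injective holomorphic map from their union to $\C^n$. Its image contains the polydisc of radius $0.55^{-\nu}r/2$ for every $\nu$, so it is onto.
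\end{proof}

With Lemma \ref{start} this gives the criterion.

\begin{theorem}\label{criterion}
Let $X$ be a complex manifold of dimension $n\geq3$. Suppose that there are $n$ pairwise separated tubes at $x_0$ with independent directions, and that one of them is injective. Then $x_0$ lies in a Fatou--Bieberbach domain of $X$.
\end{theorem}

The injectivity of one tube cannot be dropped. A product of $n$ elliptic curves has $n$ separated tubes. But a compact manifold with a nonzero holomorphic $n$-form contains no Fatou--Bieberbach domain, because $\C^n$ has no nonzero square integrable holomorphic $n$-form.

\section{The complement of a divisor in $\PP^n$}
Let $D=D_1+\dots+D_r$, $r\geq1$, be a simple normal crossings divisor in $\PP^n$ of degree at most $n$. Let $f_a$ be an equation of $D_a$, of degree $d_a$. Put $X=\PP^n\setminus D$ and $Z=D_1\cap\dots\cap D_r$.

{\it Until Theorem {\rm\ref{main}} we assume that $\dim Z=n-r\geq2$.} Then $Z$ is a connected Fano manifold. By the theorem of Campana and Koll\'ar--Miyaoka--Mori there is a morphism $\PP^1\rightarrow Z$ for which the pull back of $T_Z$ is ample (see \cite[IV.3 and V.2]{Kol}). The idea of moving such curves from the deepest stratum of $D$ into $X$ is due to Chen and Zhu \cite{CZ}. We use an explicit version, which also produces copies of $\C^*$.

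\subsection{Rational curves meeting $D$ in one or two points}
Identify $V_e=H^0(\PP^1,\OO(e))^{n+1}$ with the space of polynomial maps $x:\C\rightarrow\C^{n+1}$ of degree at most $e$. Call $x$ {\it good} if it has no zero on $\PP^1$, the bundle map
\[df(x)=(df_a(x))_a:\ \OO(e)^{n+1}\rightarrow\textstyle\bigoplus_a\OO(ed_a)\]
is surjective, and its kernel $K_x$ is a sum of line bundles of degree at least $4$. This is a Zariski open condition. For good $x$, a section of $K_x$ can be prescribed on any effective divisor of degree at most $5$. Also $H^1(K_x)=0$, so the map
\[V_e\rightarrow\textstyle\bigoplus_aH^0(\OO(ed_a)),\qquad x\mapsto(f_a(x))_a,\]
is a submersion at $x$, and the kernel of its derivative is $H^0(K_x)$.

\begin{lemma}\label{good}
For some $e\geq4$ there is a good $x\in V_e$ with all $f_a(x)=0$.
\end{lemma}
\begin{proof}
Let $x$, of degree $e>0$, define a map $\PP^1\rightarrow Z$ with $x^*T_Z$ ample. Then $df(x)$ is surjective, and the Euler sequence gives $0\rightarrow\OO\rightarrow K_x\rightarrow x^*T_Z\rightarrow0$. This sequence does not split, because its pull back to $T_{\PP^1}$ is the Atiyah sequence of $\OO(e)$. A surjection $K_x\rightarrow\OO(b)$ with $b\leq0$ would be nonzero on $\OO$, by ampleness, and would split the sequence. So $K_x$ is ample. Now replace $x(p)$ by $x(p^4)$.
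\end{proof}

Fix this $e$. A {\it type} is a vector $\mu\in\mathbb{Z}^r$ which is $0$ or, provided that $r\geq2$, a standard basis vector. Let $M_\mu$ be the variety of good $x\in V_e$ such that
\[f_a(x(p))=c_a\,p^{\mu_a}\quad(1\leq a\leq r)\quad\mbox{for some }c\in(\C^*)^r.\]
It is smooth, and it is nonempty by Lemma \ref{good} and the submersion property. For $x\in M_\mu$ the point $[x(\infty)]$ lies in $Z$, and no $[x(p)]$ with $p\in\C$ does. If $\mu=0$, the curve meets $D$ only at $p=\infty$. If $\mu_a=1$, it also meets $D_a$ transversally at $p=0$.

\begin{lemma}\label{curves}
For $x_0$ in a nonempty Zariski open subset of $X$ there are $n$ curves $x\in\bigcup_\mu M_\mu$ with $[x(1)]=x_0$, the first of type $0$, such that: each embeds $\PP^1$ in $\PP^n$; any two meet only in $x_0$; their tangents at $x_0$ are independent.
\end{lemma}
\begin{proof}
The map $M_\mu\rightarrow\C^{n+1}$, $x\mapsto x(1)$, is a submersion, since $c$ can be varied freely and $K_x$ is globally generated. Choose $\hat x_0$ in the intersection of the images for all types, which is a nonempty Zariski open set. Let $M$ be a component of the fibre over $\hat x_0$ in $M_\mu$. It is smooth, and its tangent space at $x$ consists of the sections of $K_x$ vanishing at $1$.

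For $p\in\C$, Euler's identity gives $x(p)\notin K_x|_p$. So $K_x|_p$, of dimension $n+1-r\geq3$, injects into the tangent space of $\PP^n$. The fibre $K_x|_\infty$ maps onto the tangent space of $Z$, of dimension at least $2$. By prescribing values and derivatives of sections of $K_x$ one obtains the following bounds for codimensions in $M$.

For fixed $p\neq p'$ in $\C$, the condition $[x(p)]=[x(p')]$ has codimension at least $3$. (One may suppose $p\neq1$ and use the sections vanishing at $1$ and $p'$.) For fixed $p\in\PP^1$, the vanishing of the derivative of $[x]$ at $p$ has codimension at least $2$. For a given curve $\Gamma$ and fixed $p\neq1$, the condition $[x(p)]\in\Gamma$ has codimension at least $2$ if $p\in\C$ and at least $1$ if $p=\infty$. Therefore a general $x\in M$ is an embedding and meets $\Gamma$ at most in $x_0=[\hat x_0]$.

Finally, $x\mapsto x'(1)$ is a submersion from $M$ to the affine space
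\[A_\mu=\{\xi\in\C^{n+1}:df_a(\hat x_0)\xi=\mu_af_a(\hat x_0)\mbox{ for all }a\}.\]
The spaces $A_\mu$ and the vector $\hat x_0$ together span $\C^{n+1}$. Choose the curves one at a time, beginning with type $0$. At each later stage, let $\Gamma$ be the union of the previous curves. Take a type such that $A_\mu$ is not contained in the span of $\hat x_0$ and the previous vectors $x'(1)$, and take a general $x\in M$.
\end{proof}

\subsection{The tubes around these curves}
\begin{lemma}\label{tube}
Let $x\in M_\mu$ be an embedding, with image $C$. There is a tube $T$ in $X$ at $[x(1)]$ whose direction is tangent to $C$, such that every neighbourhood of $C$ in $\PP^n$ contains $T(\delta B\times\C)$ for some $\delta>0$. If $\mu=0$, then $T$ is injective.
\end{lemma}
\begin{proof}
At $o=[x(\infty)]$ the curve $C$ has contact of order $\nu_a=ed_a-\mu_a\geq3$ with $D_a$, so it is tangent to $Z$. Choose local coordinates $(t,\xi_1,\dots,\xi_{n-1})$ centred at $o$ such that $t$ restricts to a coordinate on $C$, and $\xi_a=f_a/l^{d_a}$ for $a\leq r$. Here $l$ is a linear form with $l(o)\neq0$.

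We use the following operation on a thin neighbourhood of $C$, in which $\{t=0\}$ is a closed hypersurface. Blow up $\{t=\xi_a=0\}$ and keep a thin neighbourhood of the strict transform of $C$. This replaces the coordinate $\xi_a$ by $\xi_a/t$. The new neighbourhood maps to the old one, injectively outside $\{t=0\}$.

Apply the operation $\nu_a$ times to $\xi_a$, for each $a\leq r$. In the resulting manifold $W$ the coordinates $\xi_a/t^{\nu_a}$ do not vanish at the point of $C$ over $o$. Hence the preimage of $D$ consists of $\{t=0\}$ and, if $\mu_a=1$, a piece of $D_a$ through $[x(0)]$. These hypersurfaces are transversal to $C$.

We claim that the normal bundle $\mathcal{N}$ of $C$ in $W$ has no summand of negative degree. Consider the $\dot x\in V_e$ with $df_a(x)\dot x=\gamma_af_a(x)$ for some $\gamma\in\C^r$. Each defines a vector field $\partial$ along $C$ in $\PP^n$ such that $\partial\xi_a/\xi_a$ is regular at $o$ for $a\leq r$. If moreover $\partial t$ vanishes at $o$, then $\partial(\xi_a/t^{\nu_a})$ is regular, so $\partial$ lifts to $W$. Every $\gamma$ occurs, and one may add a section of $K_x$ with prescribed values at $1$ and $\infty$. Since $dt$ is nonzero on $T_oZ$, one can arrange that $\partial t(o)=0$ while $\dot x(1)$ is arbitrary. So the global sections of $\mathcal{N}$ generate its fibre at $p=1$, and the claim follows.

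If $\mathcal{N}$ has a summand of positive degree, choose new coordinates $\xi$ which vanish on $C$ and are adapted to the splitting of $\mathcal{N}$ at $t=0$. The operation, applied to the corresponding coordinate, lowers the degree of this summand by one and leaves the others unchanged. So we may suppose that $\mathcal{N}$ is trivial.

By Kodaira's theorem \cite{Kod}, the deformations of a compact submanifold with $H^1(\mathcal{N})=0$ form a smooth family with tangent space $H^0(\mathcal{N})$. Here this gives a map $B\times\PP^1\rightarrow W$ which is injective and locally biholomorphic along $\{0\}\times\PP^1$. After shrinking $B$ it is an open embedding. The preimage of $D$ consists of one or two sections, which we move to $p=\infty$ and $p=0$ by fibrewise M\"obius maps. Thus $B\times\C$ (if $\mu=0$) or $B\times\C^*$ (if $\mu\neq0$) embeds in $X$. Substitute $p=1+z$ or $p=e^z$, respectively. The assertion about neighbourhoods of $C$ follows from the compactness of $\PP^1$.
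\end{proof}

\begin{theorem}\label{main}
Let $n\geq2$ and let $D\subset\PP^n$ be a simple normal crossings divisor of degree at most $n$. Then every point of some nonempty Zariski open subset of $\PP^n\setminus D$ lies in a Fatou--Bieberbach domain contained in $\PP^n\setminus D$.
\end{theorem}
\begin{proof}
Suppose that $n-r\geq2$. Then $n\geq3$. Lemmas \ref{curves} and \ref{tube} give $n$ tubes at $x_0$ with independent directions, and the first is injective. They are pairwise separated, because the compact curves meet only in $x_0$. Apply Theorem \ref{criterion}.

Suppose that $r\geq n-1$. We show that $X$ has a Zariski open subset isomorphic to $(\C^*)^{n-1}\times\C$. This is clear if all $D_a$ are hyperplanes. Otherwise $D$ consists of a quadric $Q=0$ and $n-2$ hyperplanes. Choose coordinates such that $(0:\dots:0:1)\in Z$, the tangent hyperplane of the quadric at this point is $z_0=0$, and the hyperplanes are $z_1=0,\dots,z_{n-2}=0$. Then one may write $Q=z_0z_n+Q'(z_0,\dots,z_{n-1})$. On the chart $z_0=1$, the map $(z_1,\dots,z_{n-2},Q,z_{n-1})$ is the required isomorphism.

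Now $\C^*\times\C$ contains a Fatou--Bieberbach domain \cite{Ni,RR1}. By induction so does $(\C^*)^{n-1}\times\C$, and by homogeneity there is one through each of its points.
\end{proof}

Adding the hyperplane at infinity to $D$ gives the affine version.

\begin{corollary}
Let $f$ be a polynomial on $\C^n$ with $1\leq\deg f\leq n-1$. Suppose that the projective closure of $\{f=0\}$ is smooth and transversal to the hyperplane at infinity. Then there is an injective holomorphic map $F:\C^n\rightarrow\C^n$ such that $f\circ F$ has no zeros.
\end{corollary}

\section{The products $Y\times\C$}
A {\it genus one fibration} is a proper surjective holomorphic map of complex manifolds whose general fibre is a smooth connected curve of genus one.

\begin{theorem}\label{product}
Let $Y$ be a complex manifold of dimension $n-1\geq2$ with $n-1$ genus one fibrations. Suppose that their fibres through a point $y_0$ are regular fibres and have independent tangents at $y_0$. Then $(y_0,0)$ lies in a Fatou--Bieberbach domain of $Y\times\C$.
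\end{theorem}
\begin{proof}
Near a regular fibre, a genus one fibration has a holomorphic vector field without zeros which is tangent to the fibres. Its flow, started on a local section, is a tube. So one has $n-1$ tubes in $Y$ at $y_0$. Their products with a disc in $\C$ are tubes $S_1,\dots,S_{n-1}$ in $Y\times\C$. The product of a chart at $y_0$ with $\C$ is an injective tube $S_n$, and it is separated from each of the others. The other pairs need not be separated, since two fibres can meet more than once.

Apply the proof of Lemma \ref{start}, with a product chart and with the linear changes made in $Y$. It gives maps satisfying (S1) and (S2), with $g_a(0)=0$, and satisfying (S3) for the intersections with $U_n$. A multiple of the projection $Y\times\C\rightarrow\C$ serves as the function $\omega$ of Observation \ref{weak}, with $j=n$. So Proposition \ref{step} produces a star with all tubes injective. Lemma \ref{zoom} and Proposition \ref{limit} complete the proof.
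\end{proof}

\noindent{\it Examples}. Theorem \ref{product} applies to every K3 surface with two distinct elliptic fibrations. It also applies to every smooth hypersurface $Y\subset(\PP^1)^n$ of multidegree $(2,\dots,2)$ with $n\geq3$. One uses the projections that forget the factors $a$ and $n$, for $a=1,\dots,n-1$. At a general point the tangents of their fibres project to the coordinate directions of $(\PP^1)^{n-1}$.

These hypersurfaces are Oka manifolds \cite{XZ}. They have trivial canonical bundle, so they contain no Fatou--Bieberbach domain. Nevertheless the simply connected projective manifold $Y\times\PP^1$, which carries a nonzero holomorphic $(n-1)$-form, contains an open copy of $\C^n$.

\end{document}
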